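\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\act}{\mathfrak a}
\newcommand{\gene}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cl}{\mathcal C}
\newcommand{\err}{\mathfrak e}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The facilitated exclusion process in dimension $d\ge2$]{Hydrodynamic limit for the open facilitated exclusion process in dimension two and higher at high density}
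\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the symmetric \emph{facilitated exclusion process}, or conserved lattice gas, in dimension $d\ge2$. This dynamics is neither reversible nor attractive, and its active stationary states are not explicit. We show that there is $\rho_0(d)<1$ such that each density $\rho\ge\rho_0$ carries exactly one translation invariant stationary state. For the process in contact with reservoirs of speed $N^{-\theta}$, and for data in this range of densities, we derive the hydrodynamic limit. It is a nonlinear diffusion equation with Dirichlet, Robin or Neumann boundary conditions, according to the value of $\theta$. We also obtain the hydrostatic limit and Fick's law. The proof uses no reference measure. It rests on an induction on scales, in which the discrepancies created by one extra hole are absorbed by that hole.
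\end{abstract}

\maketitle

\section{Introduction}

\subsection{The facilitated exclusion process}

Lattice gases in which a particle needs a neighbour in order to move are among the simplest conservative systems with an absorbing phase. The \emph{facilitated exclusion process} (FEP), also called conserved lattice gas, was introduced in this context by Rossi, Pastor-Satorras and Vespignani \cite{RPV}. Each site of $\Z^d$ holds at most one particle. A particle is \emph{active} if one of its $2d$ neighbours is occupied, and active particles jump at rate $1$ to each empty neighbouring site.

In dimension one the macroscopic behaviour is well understood. Above density $\frac12$ the stationary states are explicit Markov chains, with a density $\act(\rho)=(2\rho-1)/\rho$ of active particles. The hydrodynamic equation $\partial_t\rho=\partial_u^2\act(\rho)$ was derived in \cite{BESS}, and extended to a Stefan problem in \cite{BES,ESZ}. Da Cunha, Erignoux and Simon \cite{DES} added reservoirs, and obtained Dirichlet, Robin or Neumann conditions according to their speed. These works use the reversibility of the dynamics on its ergodic component, or a mapping to an attractive zero-range process.

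\subsection{Higher dimensions}

Both tools disappear when $d\ge2$, which is the setting of most of the physics literature \cite{RPV,ERSS,GLS}. A jump that isolates a particle cannot be undone, and such jumps keep occurring in the active phase, so that the process is not reversible. It is not attractive either, since adding a particle can make an isolated one leave its site. No formula is known for the active stationary states. The entropy methods \cite{GPV,Yau} therefore have no reference measure to start from.

The current is still a gradient. On this basis the equation $\partial_t\rho=\Delta\act(\rho)$ is predicted in \cite{ERSS,ESS}, where $\act(\rho)$ is the active density in a stationary state whose uniqueness is part of the prediction. Little has been proved. Erignoux, Shapira and Simon \cite{ESS} showed that the mean active density of the boundary-driven stationary state is harmonic. For a variant in which the facilitating particle must stand behind the jumping one, Kim, Lee and Seo \cite{KLS} determined when the recurrent class is unique and estimated transience times; they list the hydrodynamic limit as an expected result. To our knowledge, no hydrodynamic limit was known for the FEP in any dimension $d\ge2$, in any range of active densities.

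\subsection{Active density and macroscopic limit}

We prove the prediction of \cite{ERSS,ESS} in every dimension $d\ge2$, for densities in an interval $[\rho_0,1]$ that depends only on $d$. We construct the grand-canonical states and show that they are unique. We derive $\partial_t\rho=\Delta\act(\rho)$, with the three boundary regimes of \cite{DES}, from any initial law associated with a profile. We also prove that the non-equilibrium stationary state concentrates on the stationary solution.

The dynamics is the original one: no stirring is added and no parameter of the bulk depends on $N$. On the other hand, our $\rho_0$ is very close to $1$. We prove nothing about the neighbourhood of the critical density, or about the Stefan problem expected there.

\subsection{Strategy of the proof and outline}

We use the $H^{-1}$ method of Chang and Yau \cite{CY}. It reduces the problem to a \emph{monotonicity estimate}: on large blocks, and from any initial configuration, the density and the active density deviate in the same direction from their reference values.

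To prove this estimate we follow the effect of one extra hole. At high density it moves almost as a free random walk, but from time to time it creates a pair of opposite discrepancies. Annihilation of such pairs, as in \cite{Lig}, is too slow: a pair survives up to time $t$ with probability of order $t^{-1/2}$, which is not integrable. The main new point is that a surviving pair can be absorbed by the extra hole itself, because two independent walks can be coupled with a third one so that one of them almost always ends where the third does. This gives the lifetime of the extra discrepancies a rapidly decaying tail.

The coupling only works where holes are sparse, and sparseness must be propagated in time without a maximum principle. We obtain it from the monotonicity estimate at a much smaller scale, which closes an induction. We borrow the gluing of couplings along a chain from path coupling \cite{BD}, and the iteration of Section \ref{sec:density} from Campanato's approach to regularity \cite{Gia}. The comparison with Gaussian increments, scale by scale, is inspired by work on random walks in random environment \cite{BK,SZ}.

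Section \ref{sec:model} states the results. Section \ref{sec:tools} states the two main estimates, and Section \ref{sec:hydro} deduces the hydrodynamic and hydrostatic limits. The estimates are proved in Sections \ref{sec:density}--\ref{sec:mono}. The appendix treats systems with few holes and the lattice version of the equation.

\subsection{General notations}

\begin{itemize}
\item $C$ is a constant depending only on $d$; further dependences are shown as subscripts. We write $\|X\|_j=(\E|X|^j)^{1/j}$, and $B(x,r)$ for the Euclidean ball. \emph{Dyadic} means a power of $2$.
\item On $\Z^d$, $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ and $p_t$ is the kernel of $e^{t\Delta}$. We write $p_tf$ for the convolution and $f^r=p_{r^2}f$. For $t\ge1$ and any $A$, $p_t(z)\le C_At^{-d/2}e^{-A|z|/\sqrt t}$, with an extra factor $t^{-1/2}$ for each discrete derivative.
\item A local function $f$ is identified with the field $(f_x)$ of its translates.
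\item A quantity attached to a scale $R$ is \emph{negligible} if it is $O(R^{-A})$ for every $A$. An event is \emph{overwhelming} if its complement has negligible probability.
\end{itemize}

\section{Model and main results}\label{sec:model}

\subsection{Definition of the model}

Fix $d\ge2$. For $\eta\in\{0,1\}^{\Z^d}$ let $h_x(\eta)=\eta_x\ind\{\eta_y=1\text{ for some }y\sim x\}$. The FEP on $\Z^d$ has generator
\begin{equation}\label{eq:gen}
\gene f(\eta)=\sum_x\sum_{y\sim x}h_x(\eta)(1-\eta_y)\big[f(\eta^{x,y})-f(\eta)\big],
\end{equation}
where $\eta^{x,y}$ is obtained by exchanging $\eta_x$ and $\eta_y$. Its semigroup is $P_t$. The current from $x$ to $y$ is $h_x-h_y$, so that $\gene\eta=\Delta h$.

The open process lives on $\Lambda_N=\{1,\dots,N-1\}\times(\Z/N\Z)^{d-1}$. Fix $\alpha,\beta\in[0,1]$, $\kappa>0$ and $\theta\in\mathbb R$. As in \cite{ERSS,ESS}, particles on the two faces $x_1\in\{1,N-1\}$ are always active: $h_x=\eta_x$ there. Jumps inside $\Lambda_N$ follow \eqref{eq:gen}. Each site of the face $x_1=1$ is resampled at rate $\kappa N^{-\theta}$ from the Bernoulli law of parameter $\alpha$, and each site of the other face with parameter $\beta$. We call $\gene_N$ the resulting generator. Time is not accelerated in our notation.

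\subsection{Grand-canonical states}

Let $\mu_\rho$ be the Bernoulli product measure of density $\rho$.

\begin{theorem}\label{thm:states}
There are $\rho_0<1$ and $\gamma>0$, depending only on $d$, such that the following holds for all $\rho\in[\rho_0,1]$.
\begin{enumerate}
\item There is exactly one translation invariant stationary measure $\pi_\rho$ of \eqref{eq:gen} under which the density of particles is almost surely $\rho$.
\item For every local function $f$, $|\mu_\rho(P_tf)-\pi_\rho(f)|\le C_ft^{-\gamma}$.
\item The active density $\act(\rho)=\pi_\rho(h_0)$ satisfies $\act(1)=1$ and
\[
\tfrac14(\rho'-\rho)\le\act(\rho')-\act(\rho)\le4(\rho'-\rho),\qquad\rho_0\le\rho\le\rho'\le1.
\]
\end{enumerate}
\end{theorem}

\subsection{Hydrodynamic equations}

Let $U=[0,1]\times\T^{d-1}$ and $\alpha,\beta\in[\act(\rho_0),1]$. Define on $U$
\[
h_*(u)=\begin{cases}\alpha+(\beta-\alpha)u_1&\text{if }\theta<1,\\ \alpha+(\beta-\alpha)\frac{\kappa u_1+1}{\kappa+2}&\text{if }\theta=1,\\ \frac{\alpha+\beta}2&\text{if }\theta>1.\end{cases}
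\]
A \emph{test function} is a smooth $G$ on $U$ which satisfies on $\partial U$ the condition $G=0$ if $\theta<1$, $\partial_nG+\kappa G=0$ if $\theta=1$, and $\partial_nG=0$ if $\theta>1$. Here $n$ is the outer normal.

\begin{definition}\label{def:weak}
A measurable $\rho:[0,\infty)\times U\to[\rho_0,1]$ is a \emph{weak solution} with initial profile $\rho^{\rm ini}$ if, for all $t$ and all test functions $G$,
\[
\int_U(\rho_t-\rho^{\rm ini})G\,du=\int_0^t\!\!\int_U\big(\act(\rho_s)-h_*\big)\Delta G\,du\,ds.
\]
\end{definition}

This is the equation $\partial_t\rho=\Delta\act(\rho)$. On the face $u_1=0$ its boundary condition is $\act(\rho)=\alpha$ if $\theta<1$, $\partial_1\act(\rho)=\kappa(\act(\rho)-\alpha)$ if $\theta=1$, and $\partial_1\act(\rho)=0$ if $\theta>1$. The other face is symmetric. Existence and uniqueness are recalled in Appendix \ref{app:pde}.

\subsection{Main results}

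A sequence of laws on $\{0,1\}^{\Lambda_N}$ is \emph{associated} with a profile $\rho$ if $N^{-d}\sum_xG(x/N)\eta_x\to\int_UG\rho$ in probability for every continuous $G$.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Let $d\ge2$, $\theta\in\mathbb R$ and $\alpha,\beta\in[\act(\rho_0),1]$. Suppose that the initial laws of the open process are associated with a measurable $\rho^{\rm ini}:U\to[\rho_0,1]$. Then, for every $t\ge0$, the laws at time $tN^2$ are associated with $\rho_t$, where $\rho$ is the weak solution.
\end{theorem}

\begin{theorem}[Hydrostatic limit and Fick's law]\label{thm:static}
For the same parameters, any sequence of stationary measures of $\gene_N$ is associated with $\rho_*=\act^{-1}(h_*)$. The mean current through an edge in direction $e_1$, multiplied by $N$, converges to $-\partial_1\act(\rho_*)$.
\end{theorem}

The proof of Theorem \ref{thm:hydro} applies without change on the torus.

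\section{Holes, scales and the two main estimates}\label{sec:tools}

\subsection{The dynamics of holes}

On $\Z^d$ we work with $\xi=1-\eta$, which we identify with the set of holes. Let $I_x=(1-\xi(x))\prod_{y\sim x}\xi(y)$ indicate an isolated particle, and let $g=\xi+I=1-h$. A hole jumps to a neighbouring site $y$ at rate $1-g(y)$, and
\begin{equation}\label{eq:grad}
\gene\xi=\Delta(\xi+I),\qquad0\le I_x\le\frac1{2d}\sum_{y\sim x}\xi(y).
\end{equation}
In particular, if $\xi$ is finite then $\sum_{z\in\xi_t}z$ is a martingale.

The process is built from Poisson clocks on the edges. Using the same clocks for two copies gives the \emph{basic coupling}. By the usual count of paths, if the two initial configurations and the two families of clocks agree outside a finite set $S$, then
\begin{equation}\label{eq:speed}
\Prob\big(\text{the copies differ before time $t$ at distance more than $Ct+u$ from $S$}\big)\le C|S|e^{-u}.
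\end{equation}

\subsection{Parameters}

Set
\[
j=64d,\qquad b=\frac1{3j},\qquad a=\frac{b^2}{40d},\qquad\nu=10^{-4}a,\qquad\sigma=\frac{\nu^2}{20},\qquad\sigma'=\frac\nu{10}.
\]
We then choose, in this order, a large dyadic $K_0$, a large $K$ such that $K^{1/j}$ is an integer, a small $\eps>0$ and a large $T_0$. Finally
\[
T_1=T_0^{1/\nu^2},\qquad\delta=T_1^{-d},\qquad R_*=\delta^{-1/\nu^2},\qquad\rho_0=1-R_*^{-d}.
\]
Every scale to which an estimate is applied is at least a fixed power of $T_0$. The constants in negligible bounds never depend on $T_0$. A negative power of a scale therefore absorbs any constant depending on $K_0,K,\eps$.

Fix a hole density $q=1-\rho\in[0,R_*^{-d}]$. All estimates are uniform in $q$. Let $\iota_t=\mu_\rho(P_tI_0)\in[0,q]$. Given a scale $r$, define the fields
\[
D=\xi-q,\qquad e=I-\iota_{r^2},\qquad H=D+e,\qquad\text{so that}\quad\gene D=\Delta H.
\]

\subsection{The monotonicity estimate}

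A \emph{block} of side $\ell$ is the product of a cube $\Lambda$ of side $\ell$ and the time interval $[0,\ell]$. Given an initial configuration and a field $F$, put
\[
\av F=\frac1{\ell|\Lambda|}\int_0^\ell\sum_{x\in\Lambda}\E F(\xi_s)(x)\,ds,\qquad S(r)=\av{(D^r)^2}.
\]

\begin{proposition}\label{prop:mono}
Let $r\ge T_0$ be dyadic. For every block of side at least $r^{100}$ and every initial configuration,
\begin{equation}\label{eq:M1}
\av{D^rH^r}\ge\big(\tfrac14+r^{-\nu}\big)\av{(D^r)^2+(H^r)^2}-r^{-a}.
\end{equation}
If moreover $r\ge\frac12R_*^{1/400}$, then
\begin{equation}\label{eq:M2}
\av{|e^r|}\le\eps^{1/4}S(r)^{1/2}+r^{50\nu}S(r)+r^{-a}.
\end{equation}
\end{proposition}

For $r\le R_*$, \eqref{eq:M1} is elementary. Indeed \eqref{eq:grad} gives $\xi^r\le g^r\le2\xi^r+Cr^{-2}$, hence $\xi^rg^r\ge\frac25((\xi^r)^2+(g^r)^2)-Cr^{-2}$, while $\iota_{r^2}\le q\le r^{-2}$.

\subsection{Good configurations}

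Let $\varphi_R$ be the probability on $\Z^d$ proportional to $\exp(-\sqrt{1+|z|^2/R^2})$. The deviation of $\xi$ at scale $R$ around $x$ is measured by a local mass at small scales, and by a local $H^{-1}$ norm at large scales:
\[
\Phi_R(\xi,x)=\begin{cases}\displaystyle\sum_z\varphi_R(z-x)\xi(z)&\text{if }R\le R_*,\\ \displaystyle\Big(\frac1{R^2}\int_0^{R^2}\sum_z\varphi_R(z-x)\,(p_vD)(z)^2\,dv\Big)^{1/2}&\text{if }R>R_*.\end{cases}
\]
It is compared with the threshold
\[
\vartheta(R)=R^{\nu-d}+\delta R^{-\nu}.
\]
Since $\varphi_R\le Cp_v\varphi_R$ for $v\le R^2$, the first expression for $\Phi_R$ is at most $C$ times the sum of $q$ and the second. Note also that $R^{-\sigma'}\vartheta(R)\ge R^{\nu/2-d}$ for all $R$, and $R^{-\sigma'}\vartheta(R)\ge R^{-2\nu}$ for $R>R_*$.

\begin{proposition}\label{prop:density}
Let $T_0^{\nu^3}\le R\le R_1$ be dyadic and $u\le R_1^2$. Assume that $R=R_1$ or $u\ge R_1^2/4$. If $\Phi_{R_1}(\xi,x)\le\mu\vartheta(R_1)$ with $R^{-\sigma'}\le\mu\le1$, then $\Phi_R(\xi_u,x)\le C_{K_0}\mu\vartheta(R)$ with probability overwhelming in $R$.
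\end{proposition}

\begin{definition}
A configuration $\xi$ is \emph{$t$-good at $x$} if $\Phi_R(\xi,y)\le t^{-\sigma}\vartheta(R)$ for all dyadic $R\in[t^\nu,t]$ and all $y\in B(x,t^2)$. It is \emph{$t$-very good at $x$} if this holds with $\frac14t^{-\sigma}$ in place of $t^{-\sigma}$.
\end{definition}

\begin{corollary}\label{cor:good}
Let $t\ge T_0$, let $\xi$ be $t$-good at $x$, and let $s\in[t^{2\nu},t]$. With overwhelming probability $\xi_s$, and every configuration differing from it at three sites or fewer, is $\tau$-very good at $y$ for all $\tau\in[t^{\nu/8},t/K]$ and $y\in B(x,t^2/2)$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:density} at each point of $B(x,t^2)$, with $\mu=t^{-\sigma}\vee R^{-\sigma'}$ and $R_1$ the least dyadic number above $R\vee\sqrt s$. If $R\ge\tau^\nu$, then $C_{K_0}\mu\le C_{K_0}(K^{-\sigma}+\tau^{-\sigma})\tau^{-\sigma}\le\frac18\tau^{-\sigma}$. Changing three sites modifies $\Phi_R$ by at most $CR^{-d}$ if $R\le R_*$, and by at most $CR^{-1/2}$ otherwise. Both are $o(R^{-\sigma'}\vartheta(R))$.
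\end{proof}

We shall pass from one configuration to another by \emph{moves}, each of which flips at most three sites.

\begin{lemma}\label{lem:interp}
Let $R_0\ge T_0^{\nu^3}$ and $R_1=R_0^{1/\nu^3}$. Split $\xi\triangle\zeta$ into at most $R_1$ disjoint moves, and fix at most $R_1$ sites $y$. The moves can be ordered so that every intermediate configuration $\xi'$, and every configuration within three sites of it, satisfies
\[
\Phi_R(\xi',y)\le2\max\big(\Phi_R(\xi,y),\Phi_R(\zeta,y)\big)+R^{-\sigma'}\vartheta(R)
\]
at these sites, for all dyadic $R\in[R_0,R_1]$. Moreover $\Phi_R\le R^{-\sigma'}\vartheta(R)$ with overwhelming probability under $\mu_\rho$.
\end{lemma}

\begin{proof}
Order the moves by independent uniform labels. Given the label of one move, the others precede it independently with the same probability. The mean of $\xi'$ is then a convex combination of $\xi$ and $\zeta$, up to three sites.

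If $R\le R_*$, $\Phi_R$ is a sum of independent terms bounded by $CR^{-d}$, with variance at most $CR^{-d}(\Phi_R(\xi,y)+\Phi_R(\zeta,y))$. Bernstein's inequality bounds the probability of a violation by $\exp(-R^{\nu/2}/C)$. If $R>R_*$, $\Phi_R$ is a seminorm of $D$. The centred part of $\xi'$, convolved with $p_v$, has $L^k$ norm at most $C_k(1+v)^{-d/4}$ at each site. Its seminorm thus has $L^k$ norm at most $C_kR^{-1/2}$. A union bound gives the order. The same two estimates apply to $\mu_\rho$, since $q\le R^{-d}$ when $R\le R_*$.
\end{proof}

In particular, if $\xi$ and $\zeta$ are $\tau$-very good at a point, the intermediate configurations can be taken $\tau$-good there.

\subsection{Two quadratic identities}

\begin{lemma}\label{lem:two}
Let $\varphi\ge0$ be summable, $1\le r\le R$ and $Q=\int_{r^2}^{R^2}\sum\varphi\,(p_vD)^2\,dv$. Then
\begin{multline*}
\gene Q=\sum\varphi\,(D^RH^R-D^rH^r)+O\Big(r^{-d}\sum\varphi\Big)\\
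+\int_{r^2}^{R^2}\sum_{\{x,y\}\text{ edge}}(\varphi(x)-\varphi(y))\big(p_vD(x)\,p_vH(y)-p_vH(x)\,p_vD(y)\big)\,dv.
\end{multline*}
Here $H$ is the same field at both scales. On a block of side $\ell$, it follows that
\begin{equation}\label{eq:two}
\big|\av{D^RH^R}-\av{D^rH^r}\big|\le C\big(R^2/\ell+r^{-d}\big).
\end{equation}
\end{lemma}

\begin{proof}
The drift of $(p_vD)^2$ is $2p_vD\,\Delta p_vH=\partial_v(p_vD\,p_vH)+p_vD\,\Delta p_vH-p_vH\,\Delta p_vD$. Integrate in $v$ and sum by parts. The quadratic variation is at most $\sum|\nabla p_v|^2\le Cv^{-d/2-1}$. For \eqref{eq:two} take $\varphi=\ind_\Lambda$. Then $0\le Q\le R^2|\Lambda|$, and the last bracket is $O(v^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $w(z)=\exp(-\sqrt{1+|z|^2/R^2})$, or let $w\equiv1$, $R=\infty$ and $\xi$ be finite. For $1\le\ell\le R$, put $\Gamma=\int_0^{\ell^2}p_v\,dv$ and $Q=\sum w\xi\;\Gamma*(w\xi)$. Then
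\[
\gene Q\le C\ell^{-d}\Big(\sum w\xi\Big)^2+\frac{C\ell}R\sum w\xi-\frac1d\sum_xw(x)^2\xi(x)\sum_{y\sim x}g(y).
\]
\end{lemma}

\begin{proof}
Let $f=w\xi$. The drift is $2\sum g\,\Delta(w\,\Gamma*f)$. We have $\Delta\Gamma=p_{\ell^2}-\delta_0$, $\Gamma*f\le C\ell^2w$ and $|\nabla\Gamma*f|\le C\ell w$. Hence the drift equals $2\sum wg\,p_{\ell^2}f-2\sum w^2\xi+O(\frac\ell R\sum w^2g)$. Since $\Gamma(0)-\Gamma(e_1)\le\frac1{2d}$, a jump out of $x$ contributes at most $w(x)^2(\frac1d+\frac CR)$ to the quadratic variation. Such jumps have total rate $\xi(x)(2d-\sum_{y\sim x}g(y))$. The two terms $2\sum w^2\xi$ cancel, and $\sum wg\le C\sum w\xi$.
\end{proof}

\subsection{Order of the induction}

The three remaining ingredients are proved together.
\begin{enumerate}
\item Proposition \ref{prop:density} for $R_1\le R_*$ needs no input. For $R_1>R_*$ it uses Proposition \ref{prop:mono} for $r\le R_1^{1/400}$ (Section \ref{sec:density}).
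\item The couplings of Section \ref{sec:coupling} at times up to $t$ use Proposition \ref{prop:density} for $R_1\le Kt$.
\item Proposition \ref{prop:mono} at scale $r$ uses the two previous items up to scale $r^{20}$, and \eqref{eq:M1} at scale $r^{1/10}$ (Section \ref{sec:mono}).
\end{enumerate}
Thus Proposition \ref{prop:density} up to a scale $R_1\ge R_*$ implies the same proposition up to $R_1^{10}$, and all scales are reached.

\section{Proof of Theorems \ref{thm:hydro} and \ref{thm:static}}\label{sec:hydro}

Here we admit Proposition \ref{prop:mono} and Theorem \ref{thm:states}. We also use that $\act(\rho)=1-q-\iota_\infty$ with $|\iota_{r^2}-\iota_\infty|\le r^{-a}$, which follows from Lemma \ref{lem:cauchy}. Constants may depend on $\kappa$ and on the time horizon.

Let $\Delta_N$ be the graph Laplacian of $\Lambda_N$, minus $\kappa N^{-\theta}$ times the indicator of the two faces. Then
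\[
\gene_N\eta=\Delta_N(h-h_*^N),\qquad h_*^N(x)=\alpha+(\beta-\alpha)\frac{\kappa(x_1-1)+N^\theta}{\kappa(N-2)+2N^\theta},
\]
and $h_*^N(x)-h_*(x/N)\to0$ uniformly. Let $\rho^N$ solve $\partial_t\rho^N=\Delta_N(\act(\rho^N)-h_*^N)$, starting from the cell averages of $\rho^{\rm ini}$. By Appendix \ref{app:pde}, it stays in $[\rho_0,1]$, it converges after rescaling to the weak solution, and
\begin{equation}\label{eq:H1}
\int_0^{tN^2}\sum|\nabla\rho^N|^2\le CN^d.
\end{equation}

Set $\bar D=\eta-\rho^N$ and $\bar H=h-\act(\rho^N)$. In this section $f^r=e^{r^2\Delta_N}f$, and $\|\cdot\|$ is the norm of $\ell^2(\Lambda_N)$. Take a dyadic $r$ of order $N^{1/400}$ and put $\ell=r^{100}$. We claim that, locally uniformly in $t$,
\begin{equation}\label{eq:coerc}
\E\int_0^{tN^2}\langle\bar D^r,\bar H^r\rangle\ge\frac14\E\int_0^{tN^2}\big(\|\bar D^r\|^2+\|\bar H^r\|^2\big)-o(N^{d+2}).
\end{equation}
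Cut space-time into blocks of side $\ell$. Discard the incomplete blocks and those within $\ell^2$ of the faces. In the others, the process and the kernel agree with those of $\Z^d$ up to negligible errors, by \eqref{eq:speed}. Away from the faces $|\partial_t\rho^N|$ is bounded by the neighbouring gradients. So by \eqref{eq:H1}, replacing $\rho^N$ by its mean $\rho$ over each block creates an average error $O(\ell/N)$. After this replacement, $(\bar D,\bar H)=-(D,H)+O(r^{-a})$ with $q=1-\rho$. Now \eqref{eq:M1}, applied conditionally on the configuration at the start of each block, gives \eqref{eq:coerc}.

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Let $Q=\int_{r^2}^{N^2}\|e^{v\Delta_N}\bar D\|^2dv$. The jump rates are at most the conductances of $\Delta_N$. The quadratic variation term is therefore at most $\frac12\operatorname{tr}e^{2r^2\Delta_N}\le CN^dr^{-d}$, and
\begin{equation}\label{eq:energyN}
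(\partial_t+\gene_N)Q\le\langle\bar D^N,\bar H^N\rangle-\langle\bar D^r,\bar H^r\rangle+CN^dr^{-d}.
\end{equation}
Since $\|e^{v\Delta_N}f\|$ decreases in $v$, the first term is at most $\frac18\|\bar H^r\|^2+CQ/N^2$. By \eqref{eq:coerc} and Gronwall's lemma,
\[
\E Q(tN^2)\le C\,\E Q(0)+o(N^{d+2}).
\]
For fixed $v>0$, the functions $e^{2vN^2\Delta_N}\bar D(0)$ are bounded in the rescaled discrete $H^1$ norm, hence precompact in $L^2(U)$. Since $\bar D(0)$ tends weakly to $0$ in probability, $\|e^{vN^2\Delta_N}\bar D(0)\|^2=o(N^d)$ in mean. Thus $\E Q(0)=o(N^{d+2})$, and the same holds at time $tN^2$.

Finally, let $G$ be smooth and vanish near $\partial U$. Then $\|G-e^{vN^2\Delta_N}G\|^2\le C_GvN^d$, so that
\[
N^{-d}|\langle\bar D,G\rangle|\le C_G\big(Q/(vN^{d+2})\big)^{1/2}+C_G\sqrt v.
\]
Let $N\to\infty$ and then $v\to0$. Continuous $G$ follow by approximation in $L^1$.
\end{proof}

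\begin{proof}[Proof of Theorem \ref{thm:static}]
Take for $\rho^N$ the stationary solution $\act^{-1}(h_*^N)$. As $\Delta_N$ is invertible for every $\theta$, we may integrate up to $v=\infty$ in the definition of $Q$. The first term of \eqref{eq:energyN} disappears, and stationarity gives $\E\langle\bar D^r,\bar H^r\rangle\le CN^dr^{-d}$. By \eqref{eq:coerc}, $\E\|\bar D^r\|^2=o(N^d)$, which proves the first claim. Stationarity also gives $\E h=h_*^N$, as in \cite{DES,ESS}. The mean current is then $h_*^N(x)-h_*^N(x+e_1)$, and the second claim follows.
\end{proof}

\section{Propagation of the density: proof of Proposition \ref{prop:density}}\label{sec:density}

We take $x=0$ and omit it from the notation.

\begin{lemma}\label{lem:step}
Let $R\ge T_0^{\nu^3}$ be dyadic, $R'=R/K_0$ and $u\in[R^2/4,R^2]$. Suppose $\Phi_R(\xi)\le\lambda$, where $R^{-\sigma'}\vartheta(R)\le\lambda\le\vartheta(R)$. With overwhelming probability:
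\begin{enumerate}
\item[(i)] $\Phi_R(\xi_s)\le C\lambda$ for all $s\le R^2$;
\item[(ii)] $\Phi_{R'}(\xi_s)<C\lambda$ for some $s\in\mathcal J=[u-R'^2,u-R'^2/4]$.
\end{enumerate}
The constant $C$ does not depend on $K_0$.
\end{lemma}

This implies Proposition \ref{prop:density}. Choose $K_0^\nu\ge C$, so that $C\vartheta(R)\le\vartheta(R/K_0)$. Apply (ii) and the strong Markov property at the scales $R_1,R_1/K_0,\dots$, each time with $\lambda$ equal to $\mu$ times the threshold. After each application, the time left until $u$ is in the range required for the next one. Stop at the scale in $[R,K_0R)$ and apply (i). At that scale $\Phi$ controls $\Phi_R$ up to a factor $C_{K_0}$ and, if $R\le R_*$, an additive term $Cq\le C\mu\vartheta(R)$.

In both cases of the proof we use that $p_s\varphi_{R'}\le C\varphi_R$ for $s\in[R^2/16,2R^2]$.

\subsection{The case $R\le R_*$}

Let $n=\lambda R^d\ge R^{\nu/2}$ and let $w$ be as in Lemma \ref{lem:pair}. By \eqref{eq:grad}, the drift of $\sum w\xi$ is at most $CR^{-2}\sum w\xi$. Its jumps are at most $C/R$, and its quadratic variation has rate at most $CR^{-2}\sum w\xi$. Stop it when it reaches a large multiple of $n$. Freedman's inequality \cite{Fre} and Gronwall's lemma give (i), with error probability $e^{-n/C}$.

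Now apply Lemma \ref{lem:pair} with $\ell=R^{1-\nu/(2d)}$, up to the same stopping time. We have $0\le Q\le Cn\ell^2$. The martingale part of $Q$ has jumps at most $C\ell$ and quadratic variation at most $Cn\ell^2R^2$. It therefore stays below $nR\ell$ with overwhelming probability. An isolated particle contributes to the last sum of the lemma, and $\lambda\le2R^{-\nu}$. Hence
\[
\frac1{R^2}\int_0^{R^2}\sum w^2I\,ds\le Cn\big(\lambda(R/\ell)^d+\ell/R\big)\le CnR^{-\nu/(2d)}.
\]
For a fixed $s\in\mathcal J$, Duhamel's formula reads
\[
\sum\varphi_{R'}\xi_s=\sum(p_s\varphi_{R'})\,\xi_0+\int_0^s\sum(\Delta p_{s-s'}\varphi_{R'})\,I(\xi_{s'})\,ds'+M.
\]
The first term is at most $C\lambda$. The second is at most $\lambda$, because $|\Delta p_{s-s'}\varphi_{R'}|\le C_{K_0}R^{-d-2}w^2$. The martingale term $M$ has quadratic variation at most $C_{K_0}\lambda R^{-d}$, so it is at most $\lambda$ with overwhelming probability. This proves (ii).

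\subsection{The case $R>R_*$}

Here $R^{-2\nu}\le\lambda\le2R^{-\nu}$. Write $\|f\|^2=\sum\varphi_Rf^2$, and let $r$ be the largest dyadic number below $R^{1/400}$. Cut space-time into blocks of side $r^{100}\le R^{1/4}$. On each of them $\varphi_R$ is constant up to a factor $1+O(R^{-3/4})$. Apply Proposition \ref{prop:mono} to each block conditionally on the past, and Azuma's inequality to the successive layers in time. Note that $r^{-a}\le CR^{-25\nu}$ and $S^{1/2}\le S/\lambda+\lambda$. With overwhelming probability, for all $s\le R^2$,
\begin{align}
\int_0^s\sum\varphi_RD^rH^r&\ge\frac14\int_0^s\big(\|D^r\|^2+\|H^r\|^2\big)-R^2\lambda^2,\label{eq:az1}\\
\int_0^{R^2}\sum\varphi_R|e^r|&\le\big(\eps^{1/4}\lambda^{-1}+R^{\nu/8}\big)\int_0^{R^2}\|D^r\|^2+2\eps^{1/4}R^2\lambda.\label{eq:az2}
\end{align}

\emph{Energy estimate.} Take $\varphi=\varphi_R$ in Lemma \ref{lem:two}, so that $Q=R^2\Phi_R^2+O(r^2)$. For $1\le v\le R^2$ we have $\|p_vf\|\le C\|f\|$ and $\|\nabla p_vf\|\le Cv^{-1/2}\|p_{v/2}f\|$. The integral in Lemma \ref{lem:two} is thus at most
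\[
\frac{Cr}R+\frac CR\|H^r\|\int_{2r^2}^{R^2}v^{-1/2}\|p_{v/2}D\|\,dv.
\]
Split at $v=\epsilon_0R^2$. The last term is at most $\|H^r\|(C\sqrt{\epsilon_0}\|D^r\|+C_{\epsilon_0}\Phi_R)$. Also $|\sum\varphi_RD^RH^R|\le C\Phi_R\|H^r\|$. For a small $\epsilon_0$ depending on $d$, we get
\[
\gene Q\le-\sum\varphi_RD^rH^r+\tfrac18\big(\|D^r\|^2+\|H^r\|^2\big)+CR^{-2}Q+\lambda^2.
\]
The martingale part of $Q$ has jumps at most $CR^{1-d}$, and quadratic variation at most $CR^{4-d}$ at time $R^2$. It stays below $R^2\lambda^2$ with overwhelming probability. By \eqref{eq:az1} and Gronwall's lemma we obtain (i), together with the first bound below. The second then follows from \eqref{eq:az2}:
\begin{equation}\label{eq:cacc}
\int_0^{R^2}\|D^r\|^2\le CR^2\lambda^2,\qquad\int_0^{R^2}\sum\varphi_R|e^r|\le C\eps^{1/4}R^2\lambda.
\end{equation}

\emph{Passing to the scale $R'$.} It is enough to show that
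\begin{equation}\label{eq:target}
\frac1{|\mathcal J|}\int_{\mathcal J}\frac1{R'^2}\int_0^{R'^2}\sum\varphi_{R'}(p_vD(\xi_s))^2\,dv\,ds\le C\lambda^2.
\end{equation}
This also covers the case $R'\le R_*$, since $q\le\lambda$ there. Let $R''=R'K_0^{-d-1}$. We have $\varphi_{R'}\le CK_0^d\varphi_R$ and $|\mathcal J|\ge R^2/(2K_0^2)$. By \eqref{eq:cacc}, the range $v\le R''^2$ contributes at most $CK_0^{-d}\lambda^2+r^2/R'^2$. For $v\in[R''^2,R'^2]$ we write
\[
p_vD(\xi_s)=p_{v+s}D(\xi_0)+\int_0^s\Delta p_{v+s-s'-r^2}\,e^r(\xi_{s'})\,ds'+M_{v,s}.
\]
For the first term, Jensen's inequality gives $\sum\varphi_{R'}(p_{v+s}D)^2\le C\|p_{v'}D\|^2$ for every $v'\le R^2/16$. Averaging over $v'$ bounds it by $C\lambda^2$. The kernel in the second term is at most $C_{K_0}R^{-2}\varphi_R$. By \eqref{eq:cacc}, this term is at most $C_{K_0}\eps^{1/4}\lambda e^{|y|/R}\le\lambda e^{|y|/R}$ at the site $y$, and it contributes $C\lambda^2$. Finally $M_{v,s}(y)$ has $L^k$ norm at most $C_{k,K_0}R^{-d/2}$ for every $k$. Its contribution is below $\lambda^2$ with overwhelming probability, by the inequalities of Minkowski and Markov. This proves \eqref{eq:target} and the lemma.\qed

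\section{The coupling of one extra hole}\label{sec:coupling}

\subsection{Statements}

In this section configurations are finite sets. The \emph{cloud} of a pair $(\xi,\zeta)$ is $\cl=\xi\triangle\zeta$. Its \emph{weight} at scale $\tau$ around a point $o$ is
\[
m_\tau(o)=\sum_{z\in\cl}\Big(1+\frac{|z-o|}{\sqrt\tau}\Big).
\]
The pair is \emph{neutral} if $|\zeta|=|\xi|$, and \emph{unit} if $|\zeta|=|\xi|+1$. The \emph{centre} of a unit pair is $c=\sum_{z\in\zeta}z-\sum_{z\in\xi}z$. It satisfies $|c-o|\le\sqrt\tau\,m_\tau(o)$.

A \emph{coupling of duration $u$} is a joint law of $(\xi_u,\zeta_u)$ with marginals $P_u(\xi,\cdot)$ and $P_u(\zeta,\cdot)$. Under any coupling, the final centre $c_u$ has mean $c$. In estimates on a coupling, $\cl$ and $m_\tau$ refer to the final pair. We put $J=\sum_y|I_y(\zeta_u)-I_y(\xi_u)|\le C|\cl|$. We call $\Upsilon$ the largest distance from a point of the final cloud to the initial cloud.

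\begin{proposition}\label{prop:coupling}
Let $t\ge T_0$ and $u\in[t/2,t]$. Let $(\xi,\zeta)$ be a unit pair whose cloud has diameter at most $t^\nu$, and assume that $\xi$ and $\zeta$ are $t$-good at the points of the cloud. There are a coupling of duration $u$ and a centred Gaussian vector $W$ of covariance $2u\,\mathrm{Id}$, \emph{independent of $\xi_u$}, such that, with $\eps_t=\eps^{2j}-t^{-\nu/4}$,
\begin{gather}
\E(|\cl|-1+J)^j\le\eps_t,\qquad\E|c_u-c-W|^2\le\eps_tu,\label{eq:C1}\\
\|\err\|_j\le\eps,\quad\text{where}\quad\err=m_t(c)\ind\{|\cl|>1\}+|c_u-c-W|/\sqrt t,\label{eq:C2}\\
\E\big[m_t(c)^j;\ \operatorname{diam}\cl>t^\nu\big]\le t^{-\nu/2},\label{eq:C3}\\
\E e^{\Upsilon/t}\le e^{\sqrt t}.\label{eq:C4}
\end{gather}
\end{proposition}

We write $\omega+x$ for $\omega\cup\{x\}$ when $x\notin\omega$.

\begin{lemma}[Links]\label{lem:links}
Let $t\ge T_0$. In each case below, assume that $\omega$, $\omega+x$ and the two configurations of the pair are $t$-good at the points named. There are a coupling of duration $t$ with $\E e^{\Upsilon/t}\le e^{2\sqrt t}$, and an exceptional event $\mathcal X$ with $\|(1+m_t(x))\ind_{\mathcal X}\|_j\le1/K$. Off $\mathcal X$, the final cloud lies in $B(x,3\sqrt t\log K)$ and has the following form.
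\begin{enumerate}
\item[(a)] For the pair $(\omega,\omega+x)$, it is a single point.
\item[(b)] For the pair $(\omega+x,\omega+y)$ with $|x-y|\le K^{-1/4}\sqrt t$, it has at most two points. It is empty outside an event $\mathcal E$ which satisfies
\[
\Prob(\mathcal E\mid\xi_t)\le C\log K\,|x-y|/\sqrt t,
\]
where $\xi_t$ is the first marginal.
\item[(c)] For the pair $(\omega+z,\omega+x+y)$ with $\operatorname{diam}\{x,y,z\}\le K^{-1/(4j)}\sqrt t$, and $t\ge T_0^3$, it is a single point.
\end{enumerate}
\end{lemma}

Part (a) follows at once from Proposition \ref{prop:coupling}. Take $\mathcal X=\{\err>\sqrt\eps\}\cup\{|W|>\sqrt t\log K\}$ and note that $m_t(x)\le1+|W|/\sqrt t+\err$. This gives
\begin{equation}\label{eq:single}
\|m_t(x)\|_j\le C,\qquad\|(1+m_t(x))\ind_{\mathcal X}\|_j\le C\,\Prob(\mathcal X)^{1/(2j)}+\eps\le K^{-2}.
\end{equation}
For $t\le T_1$, Proposition \ref{prop:coupling} and part (b) are proved in Appendix \ref{app:base}. The rest is an induction on $t$. In Section \ref{sec:linkproof} we deduce (b) and (c) at scale $t\ge T_0^3$ from Proposition \ref{prop:coupling} at scale $t$ and from (a), (b) at scales below $t/K^2$. In Section \ref{sec:couplingproof} we deduce Proposition \ref{prop:coupling} at scale $t>T_1$ from both statements at scales below $t/K$.

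\subsection{Steps and strategies}\label{sec:steps}

Let $\xi$ and $\zeta$ be $\tau$-very good at the points of their cloud. A \emph{step} of duration $\tau$ is the following coupling. Split the cloud into moves of the types (a), (b), (c), where (a) may add or remove a hole. Order them by Lemma \ref{lem:interp}. This gives a chain from $\xi$ to $\zeta$, to each link of which Lemma \ref{lem:links} applies. Sample the links in order, each one conditionally on the end it shares with the previous one. The final cloud is contained in the union of the clouds of the links, so its weight is at most the sum of their weights.

A step is \emph{plain} if all its moves are of type (a). By \eqref{eq:single} and Minkowski's inequality, a plain step multiplies $m_{\tau'}(o)$ by at most $C$ in $L^j$, for any $\tau'\ge\tau$ and any $o$. A general step multiplies it by at most $C\log K$.

Now let $\xi$ and $\zeta$ be $t$-good at $x$, with cloud in $B(x,t)$. A \emph{strategy with horizon $t$} is a succession of steps chosen according to the past. The durations lie in $[t^{\nu/8},t/K]$ and add up to at most $t$. The steps start at times in a fixed set of at most $t$ points of $\{0\}\cup[t^{2\nu},t]$. We allow an initial period of basic coupling, and steps consisting of one application of Proposition \ref{prop:coupling}. If, at the start of a step after time $0$, the cloud has left $B(x,t^2/2)$ or the conclusion of Corollary \ref{cor:good} fails for one of the two configurations, we \emph{abort}: the basic coupling is used until the end. Each marginal is a FEP observed at stopping times, so a strategy is a coupling.

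A step has at most $t^{3d}$ links. By Jensen's inequality, a step of duration $\tau$ satisfies $\E e^{\Upsilon/t}\le(t^{3d}e^{2\sqrt\tau})^{\tau/t}$, conditionally on the past. Multiplying these bounds and using \eqref{eq:speed}, we find for the whole strategy
\begin{equation}\label{eq:conf}
\E e^{\Upsilon/t}\le t^Ce^{2\sqrt{t/K}}\le e^{\sqrt t}.
\end{equation}
The same holds with $\Upsilon$ replaced by the sum of its values over the steps. Together with Corollary \ref{cor:good}, this shows that aborting has negligible probability. It also shows that all moments of the weights are polynomial in $t$. By the Cauchy--Schwarz inequality, aborting contributes a negligible amount to every expectation below. We therefore estimate the construction stopped at the time of abortion.

\begin{lemma}[Short dipoles disappear]\label{lem:kill}
Let $u\ge T_0^2$ and $\zeta=(\xi\setminus\{x\})+y$, with $x\in\xi$ and $|x-y|\le\ell$, where $u^{1/4}\le\ell\le d\sqrt u$. Suppose that $\xi$ and $\zeta$ are $\tau$-very good at $x$ and $y$ for all $\tau\in[\sqrt u,Ku]$. There is a strategy with horizon $Ku$ and total duration $u$ such that
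\[
\|m_u(x)\|_j\le C_K(\ell/\sqrt u)^b.
\]
\end{lemma}

\begin{proof}
We first describe a step of duration $\tau$ for a neutral pair. Match the points of $\xi\setminus\zeta$ with those of $\zeta\setminus\xi$ in any way. Let $w$ be the weight of one such dipole at scale $\tau/K$.

If $w>K^{1/4}$, use two moves (a). The final weight at scale $\tau$ has $L^j$ norm at most $C(1+wK^{-1/2})\le CK^{-1/4}w$. If $w\le K^{1/4}$, the dipole has length at most $K^{-1/4}\sqrt\tau$ and we use (b). The final weight has norm at most $C(\log K)^2K^{-1/(4j)}$. Summing over the dipoles, $\|m_\tau\|_j$ is at most $K^{-b/2}$ times the initial value of $m_{\tau/K}$.

Apply such steps with $\tau=K\ell^2,K^2\ell^2,\dots$ as long as $\tau\le u/4$. Finish with one plain step.
\end{proof}

\subsection{Proof of Lemma \ref{lem:links} (b) and (c)}\label{sec:linkproof}

Put $u=t/K^2$. The coupling has a first phase of duration $t-u$ and a second one of duration $u$.

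\emph{The Gaussian vectors.} Each of $W_x,W_y,W_z$ below is centred with covariance $2(t-u)\mathrm{Id}$.

In case (b), couple $x+W_x$ and $y+W_y$ maximally. Let
\[
\mathcal E=\{x+W_x\ne y+W_y,\ |W_x|\le\sqrt t\log K\}.
\]
The ratio of the two densities gives $\Prob(\mathcal E\mid W_x)\le C\log K\,|x-y|/\sqrt t$.

In case (c), take $W_x$ and $W_y$ independent. We claim that $W_z$ can be chosen so that
\begin{equation}\label{eq:absorb}
z+W_z\in\{x+W_x,\ y+W_y\}
\end{equation}
except with probability $C\epsilon_K$, where $\epsilon_K=\exp(-(\log K)^2/C)$. By Strassen's theorem \cite{Str}, it suffices to check that for every Borel set $A$,
\[
\Prob(z+W_z\in A)\le1-\Prob(x+W_x\notin A)\,\Prob(y+W_y\notin A)+C\epsilon_K.
\]
Call $s$ the left side. The three densities agree within a factor $1.1$ outside a set of probability $\epsilon_K$. Up to $O(\epsilon_K)$, the product is therefore at most $(1-0.9s)^2$ and at most $1.21(1-s)^2$. The first bound is below $1-s$ for $s\le\frac12$, and the second for $s\ge\frac12$. This proves the claim.

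\emph{First phase.} Sample the evolution of $\omega$ independently of the Gaussian vectors. Given it and $W_x$, sample the evolution of $\omega+x$ from the conditional law in Proposition \ref{prop:coupling}. Do the same for $\omega+y$ with $W_y$ in case (b), and for $\omega+z$ with $W_z$ in case (c). In case (c), also sample the evolution of $\omega+x+y$ given that of $\omega+x$ and $W_y$. This is legitimate because these last two variables are independent.

Let $\mathcal X_1$ be the event that one of the links has $\err>\sqrt\eps$ or $|W|>\sqrt t\log K$, or that \eqref{eq:absorb} fails in case (c). As in \eqref{eq:single}, $1+m_t(x)$ restricted to $\mathcal X_1$ has $L^j$ norm at most $CK^{-2}$. Off $\mathcal X_1$, each added hole is a single point within $\sqrt{\eps t}$ of its Gaussian target.

\emph{Second phase.} We abort under the rule of Section \ref{sec:steps}, and include abortion in $\mathcal X$. On $\mathcal X_1$ we make a plain step. In case (b) we also make a plain step on $\mathcal E$.

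In the remaining situations the cloud consists of a dipole of length at most $2\sqrt{\eps t}$, possibly empty, and in case (c) of one more hole. Apply Lemma \ref{lem:kill} to the dipole. In case (c), glue this with a link (a) for the extra hole. The dipole leaves a weight of norm at most $C_K(K\sqrt\eps)^b\le K^{-2}$.

Let $\mathcal X$ also contain $\mathcal X_1$, the survival of this dipole, and the exceptional events of the links (a) of the second phase. By \eqref{eq:single}, the total exceptional weight has norm at most $CK^{-2}\log K\le1/K$. The bound on $\Upsilon$ follows from \eqref{eq:C4} and the computation of \eqref{eq:conf}.

Finally, in case (b) the first marginal is conditionally independent of $W_y$ given $W_x$ at the end of the first phase. It then evolves by the kernel $P_u$, whatever the past. This gives the bound on $\Prob(\mathcal E\mid\xi_t)$.\qed

\subsection{Reducing a cloud to a single point}

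A \emph{round} from scale $\tau$, for a unit pair and an origin $o$, consists of $j+1$ steps.
\begin{itemize}
\item The first has duration $K\tau$. Match all points but one into dipoles. Use (b) for the dipoles whose weight at scale $\tau$ is at most $K^{1/4}$, and (a) for all other points.
\item The next have durations $K^{1+i/j}\tau$, $1\le i\le j$. If the cloud has at least three points and its diameter is small enough for (c), use (c) for one point of $\xi\setminus\zeta$ and two of $\zeta\setminus\xi$. Use (a) for all other points.
\end{itemize}

\begin{lemma}\label{lem:round}
Let $m$ be the value of $m_\tau(o)$ before a round. After the round,
\[
\big\|m_{K^2\tau}(o)\ind\{|\cl|>1\}\big\|_j\le K^{-1/8}m.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the number of links (b) of the first step for which $\mathcal E$ occurs. Each link is sampled conditionally on its first marginal. By Lemma \ref{lem:links}(b), $Z$ is therefore dominated by a sum of independent Bernoulli variables, of total mean $\bar z\le CK^{-1/2}m\log K$. Hence $\|Z\|_j\le C(1+\bar z)$, and after the first step
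\[
\|m_{K\tau}(o)\|_j\le C\|Z\|_j\log K+C+CK^{-1/4}m\le C\log K+CK^{-1/4}m.
\]
The other steps multiply this by at most $(C\log K)^j$. This proves the lemma if $m>K^{1/4}$.

Suppose $m\le K^{1/4}$. Then every dipole is treated by (b), and $\bar z\le CK^{-1/4}\log K$. Assume that $Z\le j$ and that no exceptional event occurs in the round. After the first step, the cloud has at most $2j+1$ points, within $C\sqrt{K\tau}\log K$ of $o$. At each later step its diameter is at most $CK^{-1/(2j)}\log K$ times the square root of the duration. So (c) applies, and removes two points, until one is left.

It remains to bound the weight on the other events. Since $\Prob(Z\ge k)\le\bar z^k/k!$, we have $\|Z\ind\{Z>j\}\|_j\le C\bar z$. The first step in which an exceptional event occurs has at most $K^{1/4}$ links. On that event it leaves a weight of norm at most $CK^{1/2}\log K\cdot K^{-1}$. Multiplied by $(C\log K)^{j+1}$, both contributions are below $\frac12K^{-1/8}$.
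\end{proof}

\subsection{Proof of Proposition \ref{prop:coupling} for $t>T_1$}\label{sec:couplingproof}

Let $t'=u/\lceil u^{1-\nu/4}\rceil$, which is of order $t^{\nu/4}$. We define a strategy with horizon $t$ in which all durations are multiples of $t'$. It is divided into \emph{episodes}. In each episode the origin $o$ is the centre at its start.

The initial episode starts with the basic coupling, for a time between $t^{2\nu}$ and $2t^{2\nu}$. Every later episode starts with a cloud of diameter at most $t'^\nu$, and with one application of Proposition \ref{prop:coupling} of duration $t'$. We call this a \emph{regular} step. If the cloud again has diameter at most $t'^\nu$ after it, the episode ends.

Otherwise, and always in the initial episode, we play rounds from the scales $\tau_k=K^{2k}t'$, $k\ge0$, until one of them ends with a single point. If the next round would go beyond time $u$, or would contain a step longer than $t/K$, we fill the remaining time with at most $2K+1$ plain steps instead.

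We define $W$ as a sum of increments. A regular step provides its own. For any other period we add an independent Gaussian vector of the right covariance. Given the past, each increment of $W$ is independent of the corresponding evolution of $\xi$. Hence $(\xi_u,W)$ has the required product law. The bound \eqref{eq:C4} is \eqref{eq:conf}. From now on constants may depend on $K$.

\emph{One episode.} Consider an episode other than the initial one, conditionally on its past. Let $\mathfrak m_k$ be $m_{\tau_k}(o)$ after $k$ rounds if the episode is not over by then, and $0$ otherwise. By \eqref{eq:C3} at scale $t'$ and Lemma \ref{lem:round},
\begin{equation}\label{eq:tail}
\E\,\mathfrak m_k^j\le t'^{-\nu/2}K^{-kj/8}\le t'^{-\nu/2}(\tau_k/t')^{-4}.
\end{equation}
If the episode ends with the round or the plain steps that follow round $k$, its duration is at most $C\tau_k$. On that event its final weight $m_{\tau_k}(o)$ has conditional $L^j$ norm at most $C\mathfrak m_k$. Consequently, for an episode starting at time $u-nt'$ with $n\ge2$,
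\begin{equation}\label{eq:last}
\E\big[m_t(o)^j;\ \text{the episode lasts until }u\big]\le Ct'^{-\nu/2}n^{-4}.
\end{equation}

Let $Y$ be the increment of the centre over the episode, minus that of $W$. It has mean zero. It is the sum of two orthogonal parts, coming from the regular step and from what follows. We use \eqref{eq:C1} and \eqref{eq:C2} for the first part. For the second we use \eqref{eq:tail} and $|c-o|\le\sqrt\tau\,m_\tau(o)$. This gives
\begin{equation}\label{eq:Y}
\E|Y|^2\le\big(\eps_{t'}+Ct'^{-\nu/2}\big)t',\qquad\E|Y|^j\le Ct'^{j/2}+Ct^{j/2}(t/t')^{-4}.
\end{equation}

In the initial episode, \eqref{eq:speed} gives $\E\mathfrak m_0^j\le t^{1/2}$, and \eqref{eq:tail} holds with $t^{1/2}$ in place of $t'^{-\nu/2}$. Its contribution to the left side of \eqref{eq:last} is then at most $Ct^{-3}$, and its increment satisfies $\|Y\|_j\le Ct^{1/2-3/j}$.

\emph{Summing over episodes.} There are at most $u/t'$ episodes, and the increments $Y$ are martingale differences. By \eqref{eq:Y},
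\[
\E|c_u-c-W|^2\le\big(\eps_{t'}+Ct'^{-\nu/2}\big)u.
\]
The last episode is either one regular step or is covered by \eqref{eq:last}. Summing over $n$,
\[
\E(|\cl|-1+J)^j\le\eps_{t'}+Ct'^{-\nu/2}.
\]
Since $\eps_t-\eps_{t'}=t'^{-\nu/4}-t^{-\nu/4}$ exceeds $Ct'^{-\nu/2}$, this proves \eqref{eq:C1}.

By \eqref{eq:Y} and the Burkholder--Rosenthal inequality, the maximum of the partial sums of the $Y$ has $L^j$ norm at most $C\eps^j\sqrt t$. In particular the origins of the episodes satisfy $\|\max|o-c|\,\|_j\le C\sqrt t$. Now use $m_t(c)\le m_t(o)(1+|o-c|/\sqrt t)$, and condition on the start of the last episode. If this episode is one regular step, then on $\{|\cl|>1\}$
\[
m_t(o)\le2(|\cl|-1)+\sqrt{t'/t}\;m_{t'}(o).
\]
The other possibilities are summed by \eqref{eq:last}. We get $\E[m_t(c)^j;|\cl|>1]\le C\eps^{2j}$. Thus $\|\err\|_j\le C\eps^2\le\eps$, which is \eqref{eq:C2}.

For \eqref{eq:C3}, suppose first that the last episode has duration at most $t^{\nu/2}$. The computation of \eqref{eq:conf}, with $t^{\nu/2}$ in the exponent in place of $t$, shows that the final diameter exceeds $t^\nu$ only with negligible probability. Longer episodes have $n\ge t^{\nu/4}$. By \eqref{eq:last} they contribute at most $Ct^{-3\nu/4}$. This proves \eqref{eq:C3}.\qed

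\section{Local equilibrium: proof of Proposition \ref{prop:mono} and Theorem \ref{thm:states}}\label{sec:mono}

\subsection{Comparing two configurations}

Let $r\ge T_1$ be dyadic. We say that $\xi$ is \emph{$r$-regular at $x$} if $\Phi_R(\xi,y)\le R^{-3\sigma'/4}\vartheta(R)$ for all dyadic $R\in[r^{\nu^2},r^3]$ and all $y\in B(x,r^6)$. By Lemma \ref{lem:interp} and Proposition \ref{prop:density}, the process started from $\mu_\rho$ is $r$-regular with overwhelming probability, at any given point and any given time $s\le r^2$.

Let $A_\ell$ denote the moving average over a cube of side $\ell$, and put $k_t(z)=t^{-d/2}(1+|z|/\sqrt t)^{-d-1}$.

\begin{lemma}\label{lem:compare}
Let $t\in[r,r^2]$, let $f$ be local, and set $F(\xi)=\E_\xi\,p_tf(\xi_t)(x)$. If $\xi$ and $\xi'$ are $r$-regular at $x$, then
\[
|F(\xi)-F(\xi')|\le C_f\sum_\ell(\ell/\sqrt t)^{b/2}\,\big(k_t*|A_\ell(\xi-\xi')|\big)(x)+C_ft^{-b/8},
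\]
where $\ell$ runs over the dyadic numbers in $[t^{1/4},\sqrt t]$. For $f=I_0$ one can take $C_f=\sqrt\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:speed} we may delete all holes outside $B(x,r^7)$. Take nested grids of cubes with the sides $\ell$ of the statement. Match points of $\xi\setminus\xi'$ with points of $\xi'\setminus\xi$, as many as possible in each smallest cube, then in each cube of the next size, and so on. After its turn, a cube $Q$ has $|\sum_Q(\xi-\xi')|$ unmatched points. The resulting dipoles, and the points left at the end, are our moves.

Order the moves by Lemma \ref{lem:interp}. All intermediate configurations are then $\tau$-very good on $B(x,r^5)$, for all $\tau\in[r^\nu,Kr^2]$. Moves outside $B(x,r^4)$ have a negligible total effect on $F$.

Consider a move at $z$, and a coupling of duration $t$ for it. If $y$ is within the range of $f$ from the final cloud, then $p_t(x-y)\le C_fk_t(x-z)m_t(z)^{d+1}$. The move therefore changes $F$ by at most
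\[
C_f\,k_t(x-z)\;\E\Big[m_t(z)^{d+1}\sum_y|f_y(\zeta_t)-f_y(\xi_t)|\Big].
\]
For a single point, the expectation is at most $C_f$ by \eqref{eq:single}. If $f=I_0$ it is at most $C\eps^2$, by \eqref{eq:C1}. For a dipole in a cube of side $\ell$, it is at most $C_{f,K}(\ell/\sqrt t)^b$ by Lemma \ref{lem:kill}. Treating the dipole as two single points and taking the geometric mean, we get $C_K\eps(\ell/\sqrt t)^{b/2}$ when $f=I_0$.

Sum these bounds over the moves, and average over the translates of the grids. The dipoles inside the smallest cubes give the term $t^{-b/8}$.
\end{proof}

We also need a variance bound. For an edge $\mathsf e$, let $v_{\mathsf e,u}(y)=P_uf_y(\xi^{\mathsf e})-P_uf_y(\xi)$, where $\xi^{\mathsf e}$ is the exchanged configuration. By \eqref{eq:speed}, $\|v_{\mathsf e,u}\|_{\ell^1}\le C_f(1+u)^d$. If $\xi$ is $r$-regular at $\mathsf e$ and $t^{1/(8d)}\le u\le t$, Lemma \ref{lem:kill} improves this to $C_fu^{-b/4}$. For a kernel $\chi$ and $t'\le t$, the martingale decomposition gives
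\[
\operatorname{Var}_\xi\big(\chi*f(\xi_{t'})(x)\big)\le\int_0^{t'}\sum_{\mathsf e}\E\,(\chi*v_{\mathsf e,t'-s})(x)^2\,ds,
\]
where $v$ is evaluated at $\xi_s$. Moreover $\|\chi*v\|_{\ell^2}\le\|\chi\|_{\ell^2}\|v\|_{\ell^1}$. The variance per site is therefore at most
\begin{equation}\label{eq:var}
C_f\|\chi\|_{\ell^2}^2\big(t^{1-b/2}+t^{2d+1}\mathfrak b\big),
\end{equation}
where $\mathfrak b$ is the expected fraction of the relevant space-time points at which the process is not $r$-regular.

\begin{lemma}\label{lem:cauchy}
For $T_1^2\le t\le t_1$ and $f$ local, $|\mu_\rho(P_{t_1}f)-\mu_\rho(P_tf)|\le C_{f,K}\,t^{-5a/2}$.
\end{lemma}

\begin{proof}
By summing over dyadic intervals, we may assume $t_1=t+t'$ with $t'\le t$. Take $r\in[\sqrt t,2\sqrt t]$. Let $\xi'$ have the initial law, and let $\xi$ have the law at time $t'$. Both have mean $q$.

The variance of $A_\ell\xi$ given the initial state is bounded by \eqref{eq:var}. The variance of its conditional mean is at most $C\ell^{-d}t^{1/4}$, by the Efron--Stein inequality. Indeed a single flip has an effect of $\ell^1$ norm at most $Ct^{1/8}$, by \eqref{eq:speed} if $t'\le t^{1/(8d)}$ and by \eqref{eq:single} otherwise. Thus $\E(A_\ell(\xi-\xi'))^2\le C_K\ell^{-d}t^{1-b/2}$.

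Since $d\ge2$, this is at most $C_Kt^{-3b/8}$ when $\ell\ge t^{1/2-b/(8d)}$. In Lemma \ref{lem:compare}, the smaller $\ell$ contribute at most $C_ft^{-b^2/(16d)}=C_ft^{-5a/2}$. Take expectations and use translation invariance.
\end{proof}

Within the induction, this lemma is only used for $t_1\le r^2$, where $r$ is the current scale.

\subsection{Calm blocks}

Let $r\ge\frac12R_*^{1/400}$ be dyadic. A block of side $r^{10}$, with its initial configuration, is \emph{calm} if the expected fraction of its space-time points at which the process is not $r$-regular is at most $r^{-10d}$.

\begin{lemma}\label{lem:calm}
On a calm block, $\av{(e^r)^2}\le\sqrt\eps\,S(r)+r^{-4a}$.
\end{lemma}

\begin{proof}
Write $\|F\|=\av{F^2}^{1/2}$. All fields are bounded. Discarding the first $r^2$ units of time and the sites within $r^6$ of the boundary changes these norms by $O(1/r)$. We do so whenever we shift time or use a convolution inequality.

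Let $R\in[\sqrt r,r]$ be dyadic and $t=R^2$. Compare $I^R$ at time $s$ with its conditional mean given $\xi_{s-t}$. By \eqref{eq:var}, the difference has norm at most $C_Kt^{-b/4}$. Next compare this conditional mean with $\iota_t$, by Lemma \ref{lem:compare} with an independent $\xi'$ drawn from the Bernoulli measure. Finally compare $\iota_t$ with $\iota_{r^2}$ by Lemma \ref{lem:cauchy}. We obtain
\[
\|e^R\|\le C\sqrt\eps\sum_{\ell\le R}(\ell/R)^{b/2}\|A_\ell D\|+C_Kr^{-5a/2}.
\]
The Fourier multiplier of $A_\ell$ is bounded by $C\min(1,(\ell|k|)^{-1})$. Plancherel's identity therefore gives $\|A_\ell D\|^2\le C\sum_{\ell'\le\ell}(\ell'/\ell)^2S(\ell')+Cr^{-2}$. All these sums run over dyadic numbers. Hence
\begin{equation}\label{eq:envelope}
\|e^R\|\le C\sqrt\eps\sum_{\ell\le R}(\ell/R)^{b/2}S(\ell)^{1/2}+C_Kr^{-5a/2}.
\end{equation}

Let $r_1$ maximize $\ell^{b/2}S(\ell)$ among the dyadic $\ell\le r$. The sum in \eqref{eq:envelope} is at most $C(r_1/R)^{b/4}S(r_1)^{1/2}$. If $r_1<\sqrt r$, take $R=r$, and the lemma follows. Otherwise both $\|e^{r_1}\|$ and $\|e^r\|$ are at most
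\[
X=C\sqrt\eps\,S(r_1)^{1/2}+C_Kr^{-5a/2}.
\]
By \eqref{eq:two} between the scales $r_1$ and $r$,
\[
S(r_1)\le S(r)+X\big(S(r_1)^{1/2}+S(r)^{1/2}\big)+C/r.
\]
Thus $S(r_1)\le CS(r)+C_Kr^{-5a}$, and $X^2\le C\eps S(r)+C_Kr^{-5a}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mono}}

We may assume $r\ge\frac12R_*^{1/400}$. Tile the given block by small blocks of side $r^{10}$. The remainder is a fraction $O(r^{-90})$. Each small block is considered conditionally on the configuration at its initial time. Let $\mathfrak p$ be the expected fraction of small blocks that are not calm.

Put $L=r^{20}$. Consider a small block starting at a time $s_0\ge L^2$, a site $x$ in it, and a time $s\in[s_0-L^2/2-r^{10},s_0-L^2/2]$. Suppose that $\Phi_L(\xi_s,x)\le L^{-\sigma'}\vartheta(L)$. Then the same bound holds, up to a factor $C$, at all sites within $r^{11}$ of $x$. By Proposition \ref{prop:density}, the process is $r$-regular at each point of the small block with overwhelming probability. By Markov's inequality, the small block is calm except with probability $1/r$.

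On the other hand, in both regimes of $L$,
\[
\Phi_L(\xi,x)^2\le C\sum_z\varphi_L(z-x)D^r(z)^2+Cr^2/L^2.
\]
Since $\delta^{-1}\le r^\nu$, we have $(L^{-\sigma'}\vartheta(L))^{-2}\le r^{46\nu}$. Chebyshev's inequality, averaged over $x$, $s$ and the small blocks, gives
\begin{equation}\label{eq:p}
\mathfrak p\le Cr^{46\nu}S(r)+C/r.
\end{equation}
Use Lemma \ref{lem:calm} on calm blocks, $|e^r|\le1$ on the others, and the concavity of the square root. This proves \eqref{eq:M2}.

We turn to \eqref{eq:M1}. Let $r_-$ be the largest dyadic number below $r^{1/10}$. Pointwise, $D^rH^r-\frac25((D^r)^2+(H^r)^2)\ge\frac1{10}(D^r)^2-\frac12(e^r)^2$. By Lemma \ref{lem:calm}, on a calm block
\[
\av{D^rH^r}\ge\tfrac25\av{(D^r)^2+(H^r)^2}-r^{-4a}.
\]
On any small block we may apply \eqref{eq:M1} at scale $r_-$. By Lemma \ref{lem:cauchy}, replacing $\iota_{r_-^2}$ by $\iota_{r^2}$ costs at most $r_-^{-a}$. We pass from $r_-$ to $r$ by \eqref{eq:two} on the left, and by Jensen's inequality on the right. This gives
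\[
\av{D^rH^r}\ge\big(\tfrac14+r_-^{-\nu}\big)\av{(D^r)^2+(H^r)^2}-Cr_-^{-a}.
\]
Use the first bound on calm blocks and the second on the others. On the large block, we obtain the last inequality with error $Cr_-^{-a}\mathfrak p+Cr^{-4a}$. By \eqref{eq:p} and $a=10^4\nu$, this error is at most $r^{-\nu}S(r)+r^{-a}$. Since $r_-^{-\nu}\ge2r^{-\nu}$, \eqref{eq:M1} follows. This closes the induction.\qed

\subsection{Proof of Theorem \ref{thm:states}}

By Lemma \ref{lem:cauchy}, $\mu_\rho P_t$ converges to a measure $\pi_\rho$, at the rate claimed in (2). The limit is translation invariant, and stationary by the Feller property. By Lemma \ref{lem:interp} and Proposition \ref{prop:density}, $\Phi_R(\xi_t,0)\le\vartheta(R)$ with probability overwhelming in $R$, uniformly in $t$. So the density of holes under $\pi_\rho$ is almost surely $q$.

Let $\pi$ be any translation invariant stationary measure with this last property. Apply \eqref{eq:two} on arbitrarily large blocks, and let $R\to\infty$. Since $D^R\to0$ in $L^2(\pi)$, we get $\pi(D^rH^r)\le Cr^{-d}$. By \eqref{eq:M1}, $\pi((D^r)^2)\le Cr^{-a}$. The argument for \eqref{eq:p} shows that the configuration is $r$-regular at the origin with $\pi$-probability at least $1-Cr^{46\nu-a}$. Apply Lemma \ref{lem:compare} with $t=r^2$, to $\xi$ of law $\pi$ and to a Bernoulli $\xi'$. As $A_\ell D\to0$ in $L^1$ under both laws, we find $\pi(f)-\mu_\rho(P_tf)\to0$. Hence $\pi=\pi_\rho$, which proves (1).

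Finally $\act(\rho)=1-q-\iota_\infty$, and $\act(1)=1$. Apply \eqref{eq:M1} with reference density $\rho$ to the process started from $\pi_{\rho'}$, and let $r\to\infty$. Then $D^r\to\rho-\rho'$ in $L^2$, and the mean of $H^r$ tends to $\act(\rho)-\act(\rho')$. By Jensen's inequality, the slope $s$ of $\act$ between $\rho$ and $\rho'$ satisfies $s\ge\frac14(1+s^2)$. This gives (3).\qed

\appendix

\section{Technical results}

\subsection{Systems with few holes}\label{app:base}

We prove Proposition \ref{prop:coupling} and Lemma \ref{lem:links}(b) for $T_0\le t\le T_1$. Let $x$ be a point of the cloud. Goodness at a scale of order $t$, and the choice $\delta=T_1^{-d}$, imply that $\xi\cup\zeta$ has at most $n=Ct^\nu$ points in $B(x,t)$.

\emph{Step 1: few holes move independently.} Consider a FEP with at most $n$ holes in total. Compared with independent walks, the number of suppressed jumps is $\Sigma=\sum_y\xi(y)\sum_{z\sim y}g(z)$. Lemma \ref{lem:pair} with $w\equiv1$ and $\ell^2=t$ gives $\E\int_0^t\Sigma\le Cn^2\log t$.

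Let $S_v$ be the semigroup of independent walks, and let $f$ be a symmetric function with $|f|\le1$. One jump changes $S_vf$ by at most $Cv^{-1/2}$. Duhamel's formula gives, for $s\le t$,
\begin{equation}\label{eq:indep}
\big|\E S_vf(\xi_s)-S_{s+v}f(\xi_0)\big|\le Cn^2v^{-1/2}\log t.
\end{equation}
Let $f_0$ indicate that two points are within distance $t^{1/4}$. Then $f_0\le CS_{\sqrt t}f_0$. By \eqref{eq:indep}, for $s\in[t/4,t]$,
\[
\E f_0(\xi_s)\le Cn^2\big(t^{d/4-d/2}+t^{-1/4}\log t\big).
\]
If $f_0(\xi_s)=0$, the holes do not come within distance $2$ of each other in the next $v=t^{1/4}$ units of time, with overwhelming probability. Use this with $s=u-v$, together with \eqref{eq:indep}. The law of $\xi_u$ is within $t^{-1/10}$, in total variation, of that of independent walks.

\emph{Step 2: localization.} Among the first $Cn$ annuli of width $\mathsf w=t^{1/2+\nu}$ around $x$, one contains no point of $\xi\cup\zeta$ and surrounds the cloud. Its radius is at most $Ct^{1/2+2\nu}$. It splits each configuration into an inner and an outer part, and the two outer parts coincide.

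For $\varphi(z)=\exp(\pm\sqrt{1+|z-x|^2/t})$, \eqref{eq:grad} shows that $e^{-Cs/t}\sum\varphi\xi_s$ is a supermartingale. Apply this with the plus sign to an inner part evolving alone, and with the minus sign to the outer part. With overwhelming probability, neither reaches the middle third of the annulus before time $t$. On that event, the full process is the union of the two. The inner one then uses only the clocks inside the middle sphere of the annulus, and the outer one only the other clocks.

\emph{Step 3: the coupling.} The points of the cloud, and the centre $c$, are within $Ct^{\nu(d+1)}$ of $x$. Take $W$ independent of the clocks of $\xi$, and let $[c+W]$ be the nearest lattice point. By Step 1 and the local central limit theorem, the inner part of $\zeta_u$ can be coupled so that it equals the inner part of $\xi_u$ plus the point $[c+W]$, with no other hole within distance $2$ of that point. This fails with probability at most $t^{-1/11}$. Sample the inner clocks of $\zeta$ conditionally on its inner part at time $u$. Use the same outer clocks for $\xi$ and $\zeta$.

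The bound \eqref{eq:C4} follows from \eqref{eq:speed}. On the event of Step 2, $m_t(c)\le Ct^{3\nu}$. Hence $|\cl|-1+J$, $\err$ and $m_t(c)\ind\{|\cl|>1\}$ all have $j$-th moment at most $t^{-1/12}$, and $\E\err^2\le t^{-1/12}$. This proves \eqref{eq:C1}--\eqref{eq:C3}.

For Lemma \ref{lem:links}(b), perform the first phase of Section \ref{sec:linkproof} with duration $t$. Add to $\mathcal X_1$ the failure of Step 3 for either link. Off this event the two added holes are exactly at $[x+W_x]$ and $[y+W_y]$. They coincide off $\mathcal E$, so no second phase is needed.\qed

\subsection{The lattice equation and weak solutions}\label{app:pde}

Let $(\lambda_k,G_k)$ be the eigenvalues and eigenfunctions of $-\Delta$ on $U$, with the boundary condition of the test functions. For two weak solutions $\rho,\tilde\rho$ with the same initial profile, the component on a zero mode is conserved. Moreover
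\[
\sum_{\lambda_k>0}\lambda_k^{-1}\langle\rho_t-\tilde\rho_t,G_k\rangle^2=-2\int_0^t\langle\rho_s-\tilde\rho_s,\act(\rho_s)-\act(\tilde\rho_s)\rangle\,ds\le0.
\]
This proves uniqueness.

The lattice solution $\rho^N$ stays in $[\rho_0,1]$ by the maximum principle, since $\act$ is increasing and $\alpha,\beta\in\act([\rho_0,1])$. Let $\mathcal A'=\act$ and $\psi=\act(\rho^N)-h_*^N$. Then
\[
\frac d{dt}\sum\big(\mathcal A(\rho^N)-h_*^N\rho^N\big)=\langle\psi,\Delta_N\psi\rangle.
\]
Together with $|\nabla h_*^N|\le C/N$ and Theorem \ref{thm:states}(3), this gives \eqref{eq:H1}.

Every test function $G$ has lattice approximations $G_N\to G$, uniformly, such that $N^2\Delta_NG_N\to\Delta G$ in $L^1$. For $\theta\ge1$ take $G_N(x)=G(x/N)$. For $\theta<1$ add a function which is affine in $x_1$ and of size $O(N^{\theta-1}+N^{-1})$, chosen so that $\kappa N^{-\theta}G_N=-N^{-1}\partial_nG$ on the two faces. The functions $t\mapsto N^{-d}\langle\rho^N(tN^2),G_N\rangle$ are then equicontinuous. With \eqref{eq:H1}, the Aubin--Lions lemma gives compactness of the rescaled $\rho^N$ in $L^2$ of space-time. Every limit is a weak solution. This proves existence, and the weak convergence of $\rho^N(tN^2)$ to $\rho_t$ for every $t$.\qed

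\end{document}
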